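\documentclass[a4paper, 12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\hcpa}{hcpa}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Joinings, generators and entropy]{Joinings, generators and entropy of
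W*-dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Noncommutative versions of Krieger's generator theorem and of the
Kolmogorov-Sinai theorem are proved by means of joinings. A totally ergodic
non-tracial W*-dynamical system is isomorphic to a quantum spin chain with
$d$ levels if and only if it satisfies a locality condition and its
approximation entropy is less than $\log d$. The mean entropy of the chain
can be prescribed anywhere between these two numbers. For every translation
invariant state of a spin chain, the dynamical entropy is shown to be the
mean entropy minus the density of entanglement of formation.
\end{abstract}

\maketitle

\section{Introduction}

Two theorems tie the entropy of an ergodic transformation to stationary
processes. By the Kolmogorov-Sinai theorem it is the entropy per symbol of
any finite generating process, and by Krieger's theorem \cite{K} a generating
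process with $d$ symbols exists as soon as the entropy is less than $\log d$.
In quantum statistical mechanics the place of such a process is taken by a
translation invariant state on the spin chain $\bigotimes_{\Z}M_d$. General
references are \cite{BR} for spin chains and \cite{NS} for noncommutative
entropy.

The main aim of this paper is a generator theorem for W*-dynamical systems.
A generator is a matrix subalgebra whose translates commute and generate the
von Neumann algebra, so that it presents the system as a spin chain. We call
a system local if it can be exhausted by spin chains of arbitrary dimensions.
This is the case for all spin chains, and also for chains whose sites are
hyperfinite factors. Theorem 6.4 states that a totally ergodic system with a
non-tracial state has a generator $M_d$ if and only if it is local and
\begin{equation*}
\hcpa<\log d,
\end{equation*}
where $\hcpa$ is Voiculescu's completely positive approximation entropy
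\cite{V}. Moreover, every number strictly between $\hcpa$ and $\log d$ is the
mean entropy of such a generator. We know of no earlier theorem of this kind.
Its last assertion has no classical counterpart, and shows that mean entropy
is very far from being an isomorphism invariant, even for product states.

The second aim is to find what replaces the Kolmogorov-Sinai theorem. Connes,
Narnhofer and Thirring \cite{CNT} compared their dynamical entropy $h(\psi)$
of the shift with the mean entropy $s(\psi)$ of an invariant state $\psi$. One
always has $h(\psi)\le s(\psi)$, and they raised the problem of deciding for
which states equality holds. Equality was established for particular classes
of states in \cite{CNT, PS}, and Moriya \cite{Mor} showed that either entropy
may be used in the variational principle. Theorem 4.3 gives, for every
invariant state,
\begin{equation*}
h(\psi)=s(\psi)-e(\psi),
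\end{equation*}
where $e(\psi)$ is the entanglement of formation per site between a long
interval and its complement. Combined with the generator theorem it shows that
all values $0<h<s<\log d$ occur, for factor states which are faithful on their
von Neumann algebras. In particular the equality $h=s$ asserted in the preprint
\cite{Moh} is false for such states. A different interpretation of the mean
entropy of pure states, in terms of Haag duality, was recently found by Liu
and van Luijk \cite{LL}.

Joinings entered noncommutative entropy theory with Sauvageot and Thouvenot
\cite{ST}. Our starting point is Duvenhage's construction \cite{D} of
relatively independent joinings of a system with a commutant system. It needs
a subalgebra invariant under the modular group, which the local algebras of a
spin chain usually are not. We therefore use the generalized conditional
expectations of Accardi and Cecchini \cite{AC}. The generator is found by a
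category argument in a space of joinings, a method due in the classical case
to Burton and Rothstein \cite{BuR} (also see \cite{BKS}). The required codes
come from the decoupling method of quantum information theory
\cite{HHWY, HSW}. The additional difficulty is that a code is only a
completely positive map, whereas we need a homomorphism. We overcome it by
encoding improbable states of the system as local errors of the code. This is
where the state has to be non-tracial.

Section 2 fixes the framework, and in Section 3 we study relatively
independent couplings over matrix subalgebras. These are applied to dynamical
entropy in Section 4 and to the construction of block codes in Section 5. In
Section 6 the codes are made stationary, and the generator theorem and its
consequences are derived.

\section{Basic definitions, notations and background}

We write ucp for unital completely positive. A \emph{matrix subalgebra} is a
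unital subalgebra isomorphic to some $M_k$. The usual and the normalized
traces are $\Tr$ and $\tr$. Inner products are linear in the second variable,
and intervals are intervals of integers.

\begin{definition}
A \emph{system} $\bA=(A,\mu,\alpha)$ is a von Neumann algebra $A$ with
separable predual, together with a faithful normal state $\mu$ and an
automorphism $\alpha$ preserving $\mu$. It is \emph{ergodic} if $\alpha$ fixes
only the scalars, and \emph{totally ergodic} if this holds for every
$\alpha^n$, $n\ge1$.
\end{definition}

Weakly mixing systems are totally ergodic. We let $A$ act on the GNS space $H$
of $\mu$, with cyclic vector $\Omega$, and put $\|x\|_\mu=\|x\Omega\|$. The
unitary $x\Omega\mapsto\alpha(x)\Omega$ implements $\alpha$ and also defines
dynamics on the commutant $A'$. If $\bA$ is ergodic, its only invariant vectors
are the multiples of $\Omega$ \cite[Proposition 4.2]{D}, so the Ces\`aro means
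of $\mu(x\alpha^j(y))$ converge to $\mu(x)\mu(y)$.

Fix $d\ge2$. We denote by $\cS$ the C*-algebra $\bigotimes_\Z M_d$, by $\cS_I$
the subalgebra belonging to $I\subset\Z$, and by $\gamma$ the right shift.
Elements of $\cS_I$ with $I$ finite are called local. For an invariant state
$\psi$, let $S_n(\psi)$ be the von Neumann entropy of its restriction to
$\cS_{[1,n]}$. The \emph{mean entropy}
\begin{equation*}
s(\psi)=\lim_nS_n(\psi)/n=\inf_nS_n(\psi)/n
\end{equation*}
is affine and upper semicontinuous, and equals $\log d$ only for the trace
\cite[Section 6.2]{BR}. The state $\psi$ is ergodic if the Ces\`aro means of
$\psi(a\gamma^j(b))$ converge to $\psi(a)\psi(b)$ for all local $a,b$. This
property is preserved when the same ucp map is applied at every site. We need
the quantum Shannon-McMillan theorem \cite{BKSS}:

\begin{theorem}
Let $\psi$ be ergodic, let $\rho_n$ be its density matrix on $\cS_{[1,n]}$, and
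let $\delta>0$. The spectral projection $p_n$ of $\rho_n$ for the interval
$[e^{-n(s(\psi)+\delta)},e^{-n(s(\psi)-\delta)}]$ satisfies $\psi(p_n)\to1$.
\end{theorem}

We call $p_n$ the $\delta$-\emph{typical projection}. Its rank is at most
$e^{n(s(\psi)+\delta)}$.

The usual finite dimensional entropy inequalities \cite{OP} will be used
freely. These include Fannes' continuity estimate, the Araki-Lieb inequality,
and the fact that the entropy of a mixture exceeds the average entropy by an
amount between zero and the entropy of the weights. By strong subadditivity,
the conditional entropy $S(X|Z)=S(XZ)-S(Z)$ is subadditive in $X$ and does not
decrease when a channel is applied to $Z$. Monotonicity of relative entropy
gives, for a state $\omega$ on a finite tensor product with marginals
$\omega_l$, and ucp maps $\Lambda_l$ into the factors,
\begin{equation}\label{tc}
\sum_lS(\omega_l\circ\Lambda_l)-S\Big(\omega\circ\bigotimes_l\Lambda_l\Big)
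\le\sum_lS(\omega_l)-S(\omega).
\end{equation}

\begin{definition}
A \emph{site} of $\bA$ is a matrix subalgebra $B\subset A$ whose translates
$\alpha^j(B)$, $j\in\Z$, mutually commute. They generate a spin chain
$\cB\subset A$ with local algebras $\cB_I$, and we write
$S_n(B)=S_n(\mu|_{\cB})$ and $s(B)=s(\mu|_{\cB})$. A site is a
\emph{generator} if $\cB''=A$.

A sequence of matrix subalgebras $N_k$ \emph{exhausts} $A$ if every $x\in A$ is
the strong* limit of elements $x_k\in N_k$ with $\|x_k\|\le\|x\|$. We call
$\bA$ \emph{local} if there are sites $B_k$ and integers $r_k\geq 0$ such that
the algebras $(\cB_k)_{[-r_k,r_k]}$ exhaust $A$.
\end{definition}

Thus $\bA$ has a generator $M_d$ exactly when it is isomorphic to the system
obtained by the GNS construction from an invariant state on $\cS$. By
Kaplansky's theorem such a system is local. More generally, $\bA$ is local if
$A$ is generated by commuting translates of a factor which is the weak closure
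of an increasing sequence of matrix subalgebras.

Next we recall the entropy of \cite[Section 3]{V}. For a finite set
$F\subset A$ and $\delta>0$, let $r(F,\delta)$ be the least rank of a finite
dimensional C*-algebra $C$ for which there are ucp maps $P:A\to C$ and
$Q:C\to A$ with $\mu\circ Q\circ P=\mu$ and $\|QP(x)-x\|_\mu<\delta$ for
$x\in F$. The rank is the dimension of a maximal abelian subalgebra. Then
\begin{equation*}
\hcpa(\bA)=\sup_{F,\delta}\limsup_n\frac1n\log
r\Big(\bigcup_{j=1}^n\alpha^j(F),\delta\Big).
\end{equation*}
We may take $C$ to be a full matrix algebra, by imbedding it block diagonally
and composing $Q$ with the compression to the diagonal blocks.

Most approximations will be measured by the seminorm
\begin{equation*}
|x|_\mu=\sup\{|\nu(x)|:0\le\nu\le\mu\},
\end{equation*}
which is defined for a state $\mu$ on any unital C*-algebra. The functionals
$\nu$ occurring here are $\langle\Omega,(\cdot)z\Omega\rangle$, where
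$0\le z\le1$ lies in the commutant of the GNS representation.

\begin{lemma}
(a) If $\Lambda$ is ucp, then $|\Lambda(x)|_\mu\le|x|_{\mu\circ\Lambda}$.

(b) We have $|x^*|_\mu=|x|_\mu\le\|x\|_\mu$, and for a projection $q$,
$|x-qxq|_\mu\le2\|x\|\,\mu(1-q)^{1/2}$.

(c) In a system, a bounded sequence with $|x_k-x|_\mu\to0$ converges
$\sigma$-weakly to $x$. If the $x_k$ are contractions and $x$ is unitary, then
also $\|x_k-x\|_\mu\to0$.
\end{lemma}

\begin{proof}
Part (a) is immediate. Part (b) follows from the Cauchy-Schwarz inequality and
$x-qxq=x(1-q)+(1-q)xq$. In (c) the vector $\Omega$ is cyclic for $A'$, so the
functionals $\nu$ span a dense subspace of the predual. Finally, for a
contraction $y$ and a unitary $u$,
\begin{equation}\label{unitary}
\|y-u\|_\mu^2\le2-2\re\mu(u^*y).\qedhere
\end{equation}
\end{proof}

\section{Relatively independent couplings}

In this section $\mu$ need not be faithful. We only assume that $A$ acts on
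the GNS space of the normal $\alpha$-invariant state $\mu$. Definition 2.3
still makes sense.

Let $p\in A$ be the support of $\mu$. Then $\Omega$ is cyclic and separating
for $pAp$ on $pH$, and restriction to $pH$ is an isomorphism of $A'$ onto the
commutant of $pAp$. With $J$ and $\Delta$ the modular conjugation and operator
of $pAp$, define
\begin{equation*}
\theta:A\to A',\qquad\theta(x)|_{pH}=Jpx^*pJ.
\end{equation*}
This map is equivariant, and it is ucp on the opposite algebra of $A$. Every
partition of unity in $A'$, by which we mean a finite family of positive
elements with sum $1$, is the image of one in $A$. The form
\begin{equation*}
[x,y]=\langle x\Omega,\theta(y)\Omega\rangle
=\langle\Delta^{1/4}px\Omega,\Delta^{1/4}py\Omega\rangle
\end{equation*}
is positive semidefinite. It is real on self-adjoint elements, so
\begin{equation}\label{sym}
\langle\Omega,x\theta(y)\Omega\rangle=\langle\Omega,y\theta(x)\Omega\rangle
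\qquad(x,y\in A).
\end{equation}
Writing a positive contraction in $A'$ as $\theta(y)$ with $0\le y\le1$, we
obtain $|x|_\mu\le[x,x]^{1/2}$.

Now let $N\subset A$ be a matrix subalgebra, and let $\mu|_N$ have density
$\rho$ with support $q$. The corresponding form for $(N,\mu|_N)$ is
$[a,b]_N=\Tr(a^*\rho^{1/2}b\rho^{1/2})$. For $z\in A'$ let $\rho_z$ be the
density of $\langle\Omega,(\cdot)z\Omega\rangle$ on $N$. It satisfies
$\rho_z=q\rho_zq$. Put
\begin{equation*}
G_N(z)=\rho^{-1/2}\rho_z\rho^{-1/2}+\langle\Omega,z\Omega\rangle(1-q),
\qquad E_N=G_N\circ\theta,
\end{equation*}
with inverses taken on the support. Since
$a\otimes z\mapsto\langle\Omega,az\Omega\rangle$ is a state on $N\otimes A'$,
the map $G_N$ is ucp on the opposite algebra of $A'$. Hence $E_N:A\to N$ is
ucp, and
\begin{equation}\label{adj}
[a,E_N(x)]_N=[a,x]\qquad(a\in N,\ x\in A).
\end{equation}
In particular $\mu\circ E_N=\mu$. Clearly
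$E_{\alpha(N)}\circ\alpha=\alpha\circ E_N$. For faithful $\mu$, the map $E_N$ is
the generalized conditional expectation of \cite{AC}. Applied to a partition
of unity, $G_N$ gives the ``pretty good measurement'' of \cite{HW}.

\begin{definition}
The \emph{relatively independent coupling} of $A$ and $A'$ \emph{over} $N$ is
the state on $A\odot A'$ given by
$x\otimes z\mapsto\langle\Omega,E_N(x)z\Omega\rangle$.
\end{definition}

If $\mu$ is faithful and $N$ is invariant under the modular group, then $E_N$ is
a true conditional expectation and this is the state constructed in
\cite[Section 3]{D}. The coupling can be computed from either side:
\begin{equation}\label{sides}
\langle\Omega,E_N(x)z\Omega\rangle
=\Tr(\rho^{-1/2}\rho_{\theta(x)}\rho^{-1/2}\rho_z)
=\langle\Omega,x\,\theta(G_N(z))\Omega\rangle,
\end{equation}
where the second equality uses \eqref{sym}. As $N$ grows, these couplings
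approach the diagonal one. For increasing algebras and a faithful state this
is part of the martingale theorem of Hiai and Tsukada \cite{HT}. We need the
following version.

\begin{proposition}
If the matrix subalgebras $N_k$ exhaust $A$, then $|E_{N_k}(x)-x|_\mu\to0$ for
every $x\in A$.
\end{proposition}

\begin{proof}
We use the following formula, which belongs to the calculus of Pusz and
Woronowicz \cite{PW}:
\begin{equation}\label{pw}
[x,x]=\frac1\pi\int_0^\infty\inf_{y\in A}
\big(\|x-y\|_\mu^2+t^{-1}\|y^*\|_\mu^2\big)\,t^{-1/2}\,dt.
\end{equation}
To verify it, note that the infimum is unchanged if $x$ is replaced by $pxp$
and $y$ is restricted to $pAp$. Indeed, compression by $p$ does not increase
either term, while adding $(1-p)xp$ to $y\in pAp$ accounts for the rest of
$x\Omega$ at no cost. Since $pAp\Omega$ is a core for $\Delta^{1/2}$, the
infimum is $\langle px\Omega,\Delta(\Delta+t)^{-1}px\Omega\rangle$. Integration
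gives \eqref{pw}.

The same formula holds for $[\cdot,\cdot]_N$, with $y\in N$. Therefore
$[a,a]\le[a,a]_N$ for $a\in N$. Choose $x_k\in N_k$ converging to $x$ as in
Definition 2.3. Each $y\in A$ can be approximated in the same way, and the
integrands are bounded by $\|x\|^2\min(1,t^{-1})t^{-1/2}$. So Fatou's lemma
gives $\limsup_k[x_k,x_k]_{N_k}\le[x,x]$.

Put $y_k=E_{N_k}(x)$. By \eqref{adj},
$|[x_k,x]|^2\le[x_k,x_k]_{N_k}[y_k,y_k]_{N_k}$, and $[x_k,x]\to[x,x]$. It follows
that $\liminf_k[y_k,y_k]_{N_k}\ge[x,x]$. By \eqref{adj} again,
$[y_k,x]=[y_k,y_k]_{N_k}\ge[y_k,y_k]$. Hence
\begin{equation*}
|x-y_k|_\mu^2\le[x-y_k,x-y_k]\le[x,x]-[y_k,y_k]_{N_k},
\end{equation*}
and the upper limit of the right hand side is at most zero.
\end{proof}

\begin{corollary}
Let $B_k$ and $r_k$ be as in Definition 2.3, let $F\subset A$ be finite and let
$\delta>0$. For all sufficiently large $k$, the site $B=B_k$ and the number
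$r=r_k$ satisfy
\begin{equation*}
|E_{\cB_{[1,n]}}(\alpha^j(x))-\alpha^j(x)|_\mu<\delta
\qquad(x\in F,\ n\ge1,\ r<j\le n-r).
\end{equation*}
\end{corollary}

\begin{proof}
Otherwise, translating by $-j$, we find along a subsequence intervals
$I_k\supset[-r_k,r_k]$ such that the algebras $(\cB_k)_{I_k}$ violate
Proposition 3.2.
\end{proof}

The estimate remains true when $r$ is increased. If $B$ is a generator, we
can take $B_k=B$ and $r_k=k$.

\section{Dynamical entropy}

Let $\psi$ be any invariant state on $\cS$. We apply Section 3 to the von
Neumann algebra $A\supset\cS$ of its GNS representation, and abbreviate
$N_n=\cS_{[1,n]}$ and $E_n=E_{N_n}$.

We first recall the definition from \cite{CNT}. Let $C_1,\dots,C_k$ be matrix
subalgebras of $\cS$. Consider a finite convex decomposition
$\psi=\sum p_{i_1\dots i_k}\psi_{i_1\dots i_k}$ into states. Summing over all
indices except the $l$-th gives a decomposition
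$\psi=\sum_ip^l_i\psi^l_i$. With $H$ denoting Shannon entropy,
$H_\psi(C_1,\dots,C_k)$ is the supremum of
\begin{equation}\label{cnt}
H(p)-\sum_lH(p^l)+\sum_l\Big(S(\psi|_{C_l})-\sum_ip_i^lS(\psi_i^l|_{C_l})\Big)
\end{equation}
over all such decompositions. It does not decrease if the list is replaced by
another one such that each $C_l$ is contained in a member of the new list. The
dynamical entropy of the shift is
\begin{equation*}
h(\psi)=\sup_r\lim_k\frac1kH_\psi\big(N_r,\gamma(N_r),\dots,\gamma^{k-1}(N_r)\big),
\end{equation*}
and it depends only on $A$, the state and the dynamics. For these facts see
\cite[Sections III, V and VII]{CNT}.

Define
\begin{equation*}
F_n(\psi)=\inf\Big\{\sum_ip_iS(\psi_i|_{N_n}):\psi=\sum_ip_i\psi_i\Big\},
\end{equation*}
where the infimum runs over the finite convex decompositions into states of
$\cS$, not necessarily invariant. Refining a decomposition can only lower the
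average, so this is the \emph{entanglement of formation} \cite{BDSW} between
$[1,n]$ and its complement. As observed in \cite{BNU}, such an infimum computes
the entropy of a single algebra:
\begin{equation}\label{single}
H_\psi(N_n)=S_n(\psi)-F_n(\psi).
\end{equation}

Decompositions of $\psi$ correspond to partitions of unity in $A'$. The
obstacle to computing $h(\psi)$ from \eqref{single} is that the optimal
partitions for different intervals need not admit a common refinement. We will
replace them by partitions in $\theta(N_n)$, whose translates do.

\begin{lemma}
Let $X,Y,Z$ be finite dimensional C*-algebras, with $X$ a full matrix algebra.
Let $\omega$ be a state on $X\otimes Z$, and let $\Lambda:X\to X$ and
$\Gamma:Y\to Z$ be ucp. Then
\begin{equation*}
S(X|Y)_{\omega\circ(\Lambda\otimes\Gamma)}-S(X|Y)_{\omega\circ(\id\otimes\Gamma)}
\le S(X|Z)_{\omega\circ(\Lambda\otimes\id)}-S(X|Z)_\omega.
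\end{equation*}
\end{lemma}

\begin{proof}
Dilate $\Lambda$ to an isometry with output $X$ and environment $W$. In the
dilated state the left hand side is $-S(W|XY)$ and the right hand side is
$-S(W|XZ)$. Since $XY$ is obtained from $XZ$ by a channel, the claim follows.
\end{proof}

\begin{proposition}
Let $\varepsilon>0$. For all sufficiently large $n$, every finite convex
decomposition $\psi=\sum_ip_i\psi_i$ satisfies
\begin{equation*}
\sum_ip_iS(\psi_i\circ E_n|_{N_n})\le\sum_ip_iS(\psi_i|_{N_n})+\varepsilon n.
\end{equation*}
\end{proposition}

\begin{proof}
With $b^T$ the transpose of $b$, the formula
$\hat\psi(a\otimes b)=\langle\Omega,a\theta(b^T)\Omega\rangle$ defines a
translation invariant state on $\cS\otimes\cS$. For finite intervals $I,L$, let
$S(I|L)$ be the conditional entropy of $\cS_I\otimes1$ given $1\otimes\cS_L$ in
this state. It decreases as $L$ grows. The sequence $f(n)=\inf_LS([1,n]|L)$ is
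subadditive and $|f(n)|\le n\log d$. Put $f_*=\inf_nf(n)/n$, and choose $K$ and
$L_0$ with
\begin{equation}\label{fk}
S([1,K]|L_0)<K(f_*+\varepsilon/2).
\end{equation}

Let $S'(I|L)$, for $I\subset[1,n]$, be the same conditional entropy in the state
$\hat\psi\circ(E_n\otimes\id)$. Apply Corollary 3.3 to a basis of $N_K$. By
continuity there is $r\ge K$, independent of $n$, such that
$S'(j+[1,K]\,|\,j+L_0)$ also satisfies the bound \eqref{fk} whenever
$r<j\le n-r$. Disjoint intervals $j+[1,K]$ of this kind cover all but at most
$2r+2K$ points of $[1,n]$. By subadditivity, for all sufficiently large $L$,
\begin{equation*}
S'([1,n]|L)\le n(f_*+\varepsilon/2)+(4r+4K)\log d.
\end{equation*}
On the other hand $S([1,n]|L)\ge nf_*$. So, once $n$ is large,
\begin{equation}\label{loss}
S'([1,n]|L)-S([1,n]|L)\le\varepsilon n
\end{equation}
for all sufficiently large $L$.

Write $p_i\psi_i=\langle\Omega,(\cdot)\theta(m_i)\Omega\rangle$, with $(m_i)$ a
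partition of unity in $A$. Suppose first that the $m_i$ lie in some $\cS_L$.
Apply Lemma 4.1 with $\Lambda=E_n|_{N_n}$, with $Y$ abelian, and with $\Gamma$
sending the minimal projections of $Y$ to the $m_i^T$. The conditional entropies
given $Y$ are the two averages in the statement, which therefore follows from
\eqref{loss}. In general, replace $m_i$ by $E_{\cS_L}(m_i)$. By Proposition 3.2
and \eqref{sym}, the resulting functionals converge to $p_i\psi_i$ on $N_n$ as
$L$ increases to $\Z$, and the inequality passes to the limit.
\end{proof}

We can now compute the dynamical entropy.

\begin{theorem}
For every invariant state $\psi$ on $\cS$ the limit
$e(\psi)=\lim_nF_n(\psi)/n$ exists, and
\begin{equation*}
h(\psi)=\lim_n\frac1nH_\psi(\cS_{[1,n]})=s(\psi)-e(\psi).
\end{equation*}
In particular $h(\psi)=s(\psi)$ if and only if $F_n(\psi)=o(n)$.
\end{theorem}

\begin{proof}
The algebras $N_r,\dots,\gamma^{k-1}(N_r)$ lie in $N_{k+r-1}$. By monotonicity
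and \eqref{single}, $h(\psi)\le s(\psi)-\limsup_nF_n(\psi)/n$.

For the other direction let $\varepsilon>0$, and take $n$ as in Proposition 4.2.
Choose a decomposition with
$\sum_ip_iS(\psi_i|_{N_n})\le F_n(\psi)+\varepsilon n$, and write
$p_i\psi_i=\langle\Omega,(\cdot)z_i\Omega\rangle$ with $(z_i)$ a partition of
unity in $A'$. The elements $Q_i=G_{N_n}(z_i)$ form a partition of unity in
$N_n$. Hence the elements
\begin{equation*}
\theta\big(Q_{i_1}\gamma^n(Q_{i_2})\cdots\gamma^{(k-1)n}(Q_{i_k})\big)
\end{equation*}
form one in $A'$, and define a decomposition of $\psi$ with $k$ indices. By
\eqref{sides}, its $l$-th marginal decomposition is the translate by $(l-1)n$ of
$\psi=\sum_ip_i\,\psi_i\circ E_n$. Its weights are
$\psi(Q_{i_1}\gamma^n(Q_{i_2})\cdots)$, so \eqref{tc} gives
\begin{equation*}
\sum_lH(p^l)-H(p)\le kS_n(\psi)-S_{kn}(\psi)\le k\big(S_n(\psi)-ns(\psi)\big).
\end{equation*}
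Inserting this in \eqref{cnt} and using Proposition 4.2, we obtain
\begin{equation*}
H_\psi\big(N_n,\gamma^n(N_n),\dots,\gamma^{(k-1)n}(N_n)\big)
\ge k\big(ns(\psi)-F_n(\psi)-2\varepsilon n\big).
\end{equation*}
The left hand side is at most
$H_\psi(N_n,\gamma(N_n),\dots,\gamma^{kn-1}(N_n))$. Dividing by $kn$ and letting
$k\to\infty$ gives $h(\psi)\ge s(\psi)-F_n(\psi)/n-2\varepsilon$ for all large
$n$. Thus $h(\psi)\ge s(\psi)-\liminf_nF_n(\psi)/n$, and the theorem follows.
\end{proof}

\section{Block codes}

We return to a system $\bA$, so $\mu$ is faithful from now on. Let $\cJ$ be the
set of ucp maps $\Phi:\cS\to A$ with $\Phi\circ\gamma=\alpha\circ\Phi$. Such a map
is the same as a joining of the spin chain, in the state $\mu\circ\Phi$, with the
commutant of $\bA$, the joining being
$a\otimes z\mapsto\langle\Omega,\Phi(a)z\Omega\rangle$. With pointwise
$\sigma$-weak convergence, $\cJ$ is a compact metrizable convex set. We measure
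the failure of a ucp map $\Phi$ to be multiplicative by
\begin{equation*}
D(\Phi,a)=\mu(\Phi(a^*a))-\|\Phi(a)\|_\mu^2\ge0.
\end{equation*}

\begin{definition}
A \emph{block code} is a ucp map $\Gamma:\cS_{[1,N]}\to\cB_{[1,N]}$, where
$B\ne\C1$ is a site of $\bA$. Let $\Gamma_0:\cS\to\cB$ be the tensor product of
its translates over the blocks $kN+[1,N]$, $k\in\Z$. We put
\begin{equation*}
\Gamma_j=\alpha^{-j}\circ\Gamma_0\circ\gamma^j,\qquad
\bar\Gamma=\frac1N\sum_{j=1}^N\Gamma_j\in\cJ.
\end{equation*}
\end{definition}

The goal of this section is to approximate a given joining by a block code
which is nearly multiplicative and nearly onto. The first lemma makes a channel
reversible while keeping its local behaviour. Its proof adapts the Gaussian
decoupling argument of \cite{HSW}; also see \cite{HHWY}.

\begin{lemma}
Let $\beta$ be an ergodic state on $\bigotimes_\Z M_k$, let
$\Lambda:M_g\to M_k$ be ucp, and put $\beta'=\beta\circ\Lambda^{\otimes\Z}$.
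Suppose $s(\beta)<t<s(\beta')$, and let $\varepsilon>0$. For all sufficiently
large $m$ there is a ucp map $\Lambda':M_g^{\otimes m}\to M_k^{\otimes m}$ with
the following properties, where $\beta$ is restricted to $M_k^{\otimes m}$.

(a) $|\Lambda'(a)-\Lambda^{\otimes m}(a)|_\beta\le\varepsilon$ for every
contraction $a$ belonging to a single tensor factor.

(b) For every contraction $x\in M_k^{\otimes m}$ there is a contraction $b$ with
$|\Lambda'(b)-x|_\beta\le\varepsilon$.

(c) $|S(\beta\circ\Lambda')-mt|\le\varepsilon m$.
\end{lemma}

\begin{proof}
Below $o(1)$ refers to $m\to\infty$, and a subscript on an operator denotes its
partial trace onto the indicated space. Let $\cK=(\C^k)^{\otimes m}$ and
$\cL=(\C^g)^{\otimes m}$. Let $\rho$ be the density of $\beta$ on $\cK$, and let
$\xi\in\cK\otimes\bar\cK$ correspond to the operator $\rho^{1/2}$. Define a
density matrix $\omega$ on $\cL\otimes\bar\cK$ by
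\begin{equation*}
\Tr(\omega(a\otimes z))=\langle\xi,(\Lambda^{\otimes m}(a)\otimes z)\xi\rangle.
\end{equation*}
Choose $\delta>0$ with $t+3\delta<s(\beta')$. Let $p$ and $p'$ be the
$\delta$-typical projections of $\beta$ and $\beta'$, and let $\bar p$ be the
conjugate of $p$. Then $\omega^0=(p'\otimes\bar p)\omega(p'\otimes\bar p)$
satisfies
\begin{equation*}
\|\omega-\omega^0\|_1=o(1),\qquad\omega^0_{\cL}\le e^{-m(s(\beta')-\delta)}1.
\end{equation*}

Put $L=\lceil e^{m(t-s(\beta))}\rceil$ and $W=\bar p\bar\cK\otimes\C^L$, so that
$\dim W\le2e^{m(t+\delta)}$. Let $\eta$ be a centered complex Gaussian vector in
$\cL\otimes W$ with covariance $\Sigma=\omega^0\otimes L^{-1}1$, and let
$R=|\eta\rangle\langle\eta|$. Write $\cL=X\otimes Y$, where $Y$ is one of the $m$
tensor factors. Wick's formula gives
$\mathbb{E}\Tr(R_{YW}^2)=\Tr(\Sigma_{YW}^2)+\Tr(\Sigma_X^2)$, and therefore
\begin{equation*}
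\mathbb{E}\|R_{YW}-\Sigma_{YW}\|_2^2=\Tr(\Sigma_X^2)
\le g\,e^{-m(s(\beta')-\delta)}.
\end{equation*}
Multiplying by $\dim(Y\otimes W)$, we find that
$\mathbb{E}\|R_{YW}-\Sigma_{YW}\|_1^2\le2g^2e^{-m\delta}$. The sum of these bounds
over the $m$ choices of $Y$ tends to zero. So we can fix $\eta$ such that,
simultaneously for all $Y$,
\begin{equation}\label{dec}
\|R_{YW}-\omega_{Y\bar\cK}\otimes L^{-1}1\|_1=o(1).
\end{equation}

Let $\zeta\in\C^L\otimes\C^L$ be a maximally entangled unit vector, and view
$\xi'=(p\otimes1)\xi\otimes\zeta$ as an element of
$(p\cK\otimes\C^L)\otimes W$. By \eqref{dec}, the vectors $\xi'$ and $\eta$ have
marginals on $W$ which are $o(1)$ apart in trace norm. Regard both vectors as
Hilbert-Schmidt operators on $\bar W$. By the Powers-St{\o}rmer inequality their
absolute values are $o(1)$ apart in Hilbert-Schmidt norm. Since
$\dim(p\cK\otimes\C^L)=\dim W\le\dim\cL$ for large $m$, their polar
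decompositions give an isometry $V:p\cK\otimes\C^L\to\cL$ with
\begin{equation}\label{uhl}
\|(V\otimes1)\xi'-\eta\|=o(1).
\end{equation}
Define
\begin{equation*}
\Lambda'(a)=(\id\otimes\tr)(V^*aV)+\tr(a)(1-p).
\end{equation*}

A functional $0\le\nu\le\beta$ has the form
$\langle\xi,((\cdot)\otimes z)\xi\rangle$ with $0\le z\le1$. For a contraction
$a$, it follows from \eqref{uhl} that
\begin{equation*}
\nu(\Lambda'(a))=\langle\eta,(a\otimes z\otimes1)\eta\rangle+o(1),
\end{equation*}
uniformly in $a$ and $z$. Together with \eqref{dec} this proves (a). For (b) take
$b=V(pxp\otimes1)V^*$. Then $\Lambda'(b)=pxp+\tr(b)(1-p)$, and Lemma 2.4(b)
applies. Lastly, the density of $\beta\circ\Lambda'$ is within $o(1)$ in trace norm
of $V(p\rho p\otimes L^{-1}1)V^*$. By Fannes' inequality its entropy is
$S(\rho)+\log L+o(m)=mt+o(m)$, which is (c).
\end{proof}

The second lemma makes any sufficiently long code nearly multiplicative. The
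code is altered only outside the typical subspace.

\begin{lemma}
Let $\bA$ be ergodic, and let $B$ be a site such that $\mu|_{\cB}$ is not the
trace. Let $w\ge1$ and $\varepsilon>0$. For all sufficiently large $n$ and every
ucp map $\Gamma:\cS_{[1,n]}\to\cB_{[1,n]}$, there is a ucp map $\Gamma'$ between the
same algebras such that $|\Gamma'(a)-\Gamma(a)|_\mu\le\varepsilon$ for all
contractions $a$, and $D(\Gamma',a)\le\varepsilon$ for all contractions $a$
supported in an interval of length $w$.
\end{lemma}

\begin{proof}
Let $B\cong M_k$ and $\cB_{[1,n]}=B(\cK)$. We have $s(B)<\log k$. By Theorem 2.2
there are projections $q\in B(\cK)$ such that $\mu(q)\to1$ and, for large $n$,
\begin{equation*}
nd^{2w}\rank q\le k^n=\dim\cK.
\end{equation*}
Write $\Gamma(a)=V^*(a\otimes1)V$ with an isometry $V$, the auxiliary space having
dimension at least $k^n$. Let $T$ be the span of the spaces $(a\otimes1)Vq\cK$,
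where $a$ runs over the elements supported in subintervals of $[1,n]$ of length
$w$. Then $Vq\cK\subset T$ and $\dim T\le\dim\cK$. Hence there is an isometry $V'$
on $\cK$ with $V'q=Vq$ whose range contains $T$. Put
$\Gamma'(a)=V'^*(a\otimes1)V'$.

Since $q\Gamma'(a)q=q\Gamma(a)q$, Lemma 2.4(b) gives
$|\Gamma'(a)-\Gamma(a)|_\mu\le4\mu(1-q)^{1/2}$ for every contraction $a$. If $a$ is
supported in an interval of length $w$, then the contraction
$y=(1-V'V'^*)(a\otimes1)V'$ satisfies $yq=0$. Therefore
$D(\Gamma',a)=\mu(y^*y)\le\mu(1-q)$.
\end{proof}

\begin{proposition}
Let $\bA$ be local and totally ergodic, with $\mu$ not a trace. Let $\Phi\in\cJ$
and suppose that $\hcpa(\bA)<c<s(\mu\circ\Phi)$. Given a finite set $F\subset\cS$
of local contractions, a unitary $u\in A$ and $\varepsilon>0$, there is a block
code $\Gamma:\cS_{[1,N]}\to\cB_{[1,N]}$ such that:

(a) $|\bar\Gamma(a)-\Phi(a)|_\mu<\varepsilon$ for $a\in F$;

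(b) $\frac1N\sum_{j=1}^ND(\Gamma_j,a)<\varepsilon$ for $a\in F$;

(c) $|\bar\Gamma(b)-u|_\mu<\varepsilon$ for some contraction $b\in\cS$;

(d) $|S(\mu\circ\Gamma)-cN|<\varepsilon N$ and $S_N(B)<N(s(B)+\varepsilon)$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. The constants in $O(\delta)$ below depend only on $d$. Put
$\psi=\mu\circ\Phi$ and $F'=\Phi(F)\cup\{u\}$. We divide the proof into four parts.

(i) We first factor an approximation of $\Phi$ through a small algebra. Choose $B$
and $r$ as in Corollary 3.3 for $F'$ and $\delta$, with $F\subset\cS_{[-r,r]}$.
Since $\mu$ is not a trace, we can take $B$ so far out in the exhausting sequence
that $\mu|_{\cB}$ is not the trace. For all large $K$, the definition of $\hcpa$
provides $k<e^{cK}$ and ucp maps $P:A\to M_k$ and $Q:M_k\to A$ with
$\mu\circ Q\circ P=\mu$ and
\begin{equation*}
\|QP(\alpha^i(x))-\alpha^i(x)\|_\mu<\delta\qquad(x\in F',\ 1\le i\le K).
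\end{equation*}
We take $K$ so large that, in addition, $2r<\delta K$ and
\begin{equation}\label{gap}
S_K(B)-Ks(B)<K(s(\psi)-c).
\end{equation}
Define
\begin{equation*}
\Theta=E_{\cB_{[1,K]}}\circ Q:M_k\to\cB_{[1,K]},\qquad
\Lambda=P\circ\Phi:\cS_{[1,K]}\to M_k.
\end{equation*}
Then $\mu\circ\Theta\circ\Lambda=\psi$ on $\cS_{[1,K]}$. By Lemma 2.4 and the choice
of $B$,
\begin{equation}\label{comp}
|\Theta P(\alpha^i(x))-\alpha^i(x)|_\mu<2\delta\qquad(x\in F',\ r<i\le K-r).
\end{equation}

(ii) View $\cB$ as a chain of blocks of length $K$. Since $\alpha^K$ is ergodic, the
state $\beta=\mu\circ\Theta^{\otimes\Z}$ is ergodic, and $s(\beta)\le\log k<cK$. For
$\beta'=\beta\circ\Lambda^{\otimes\Z}$, the inequalities \eqref{tc} and \eqref{gap} give
\begin{equation*}
s(\beta')\ge S_K(\psi)-\big(S_K(B)-Ks(B)\big)>cK.
\end{equation*}
Apply Lemma 5.2 with $t=cK$ and error $\delta$. For large $m$ we obtain $\Lambda'$, and
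with $n=mK$ a ucp map
\begin{equation*}
\Gamma^{(1)}=\Theta^{\otimes m}\circ\Lambda':\cS_{[1,n]}\to\cB_{[1,n]}.
\end{equation*}
Call $j\in[1,n]$ \emph{good} if $j=lK+i$ with $r<i\le K-r$. For good $j$, Lemma
5.2(a) and \eqref{comp} give
\begin{equation}\label{good1}
|\Gamma^{(1)}(\gamma^j(a))-\alpha^j(\Phi(a))|_\mu=O(\delta)\qquad(a\in F).
\end{equation}
Applying Lemma 5.2(b) to $P(\alpha^i(u))$, placed in the $(l+1)$-th factor, we also
find a contraction $b_j\in\cS_{[1,n]}$ with
\begin{equation}\label{good2}
|\Gamma^{(1)}(b_j)-\alpha^j(u)|_\mu=O(\delta).
\end{equation}
Furthermore $|S(\mu\circ\Gamma^{(1)})-cn|\le\delta n$.

(iii) Take $m$ large enough to apply Lemma 5.3 to $\Gamma^{(1)}$, with $w=2r+1$ and
error $\delta$. Call the result $\Gamma^{(2)}$, and put
$\Gamma^{(3)}=(1-\delta)\Gamma^{(2)}+\delta\tr(\cdot)1$. Then \eqref{good1} and
\eqref{good2} hold for $\Gamma^{(3)}$, and $D(\Gamma^{(3)},\gamma^j(a))=O(\delta)$ for
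good $j$ and $a\in F$. The states $\mu\circ\Gamma^{(3)}$ and $\mu\circ\Gamma^{(1)}$ are
$O(\delta)$ apart in norm, so their entropies differ by $O(\delta n)+O(1)$.

Now add one more site, which will signal the end of a block. Fix a rank one
projection $\chi\in\cS_{\{0\}}$, put $N=n+1$, and let $\Gamma$ be the tensor product
of $\Gamma^{(3)}$ with the pure state at site $N$ supported by $\gamma^N(\chi)$. For
large $m$, all but a fraction $O(\delta)$ of the $j\in[1,N]$ are good. For good $j$ and
$a\in F$ we have $\Gamma_j(a)=\alpha^{-j}(\Gamma^{(3)}(\gamma^j(a)))$. This proves (a),
(b) and (d), provided $\delta$ is small and $m$ is large.

(iv) To prove (c) we must read off $j$ from $\cS$. For $1\le j\le N$ and an integer
$M$, define commuting projections
\begin{equation*}
f_j=\prod_{l=2}^{M+1}\gamma^{lN-j}(\chi),\qquad f_j'=f_j\prod_{i\ne j}(1-f_i).
\end{equation*}
The $f_j'$ are mutually orthogonal, and $\Gamma_j(f_j)=1$. At every site $v$ of a block
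other than the last, $\Gamma(\gamma^v(\chi))\le1-\delta/2$, because of the trace term in
$\Gamma^{(3)}$. Hence $\Gamma_j(f_i)\le(1-\delta/2)^M$ for $i\ne j$. For large $M$ it
follows that $\|\Gamma_j(1-f_j')\|\le\delta^2$ for all $j$.

The $f_j'$ are supported in $[N,\infty)$, and the $\gamma^{-j}(b_j)$ to the left of $N$.
Therefore
\begin{equation*}
b=\sum_{j\ \mathrm{good}}f_j'\,\gamma^{-j}(b_j)
\end{equation*}
is a contraction. For good $j$ we have $(b-\gamma^{-j}(b_j))f_j'=0$, so the Schwarz
inequality gives $\|\Gamma_j(b-\gamma^{-j}(b_j))\|\le2\delta$. By \eqref{good2},
$|\Gamma_j(b)-u|_\mu=O(\delta)$ for good $j$. Averaging over $j$ proves (c).
\end{proof}

\section{Generators}

The average $\bar\Gamma$ need not be nearly multiplicative, even when all the
$\Gamma_j$ are. We remedy this by letting rare markers in the system itself decide
where the blocks begin, as one does with Rokhlin towers in the classical case.

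\begin{proposition}
Let $\bA$ be totally ergodic, and let $\Gamma:\cS_{[1,N]}\to\cB_{[1,N]}$ be a block
code. There is a sequence $\Phi_\ell\in\cJ$ converging to $\bar\Gamma$ such that
\begin{equation}\label{defect}
\lim_\ell D(\Phi_\ell,a)=\frac1N\sum_{j=1}^ND(\Gamma_j,a)
\end{equation}
for all local $a$, and such that every limit point of $s(\mu\circ\Phi_\ell)$ lies between
\begin{equation*}
\frac{S(\mu\circ\Gamma)}N-\Big(\frac{S_N(B)}N-s(B)\Big)\qquad\text{and}\qquad
\frac{S(\mu\circ\Gamma)}N.
\end{equation*}
\end{proposition}

\begin{proof}
Let $B\cong M_k$. The diagonal subalgebra of $\cB$ describes a stationary ergodic
process with symbols $0,\dots,k-1$. For $\ell\ge2$, say that there is a \emph{marker} at
$i$ if the word $10\cdots0$ of length $\ell$ occupies $[i,i+\ell-1]$. Let $m_i$ be the
corresponding projection and $p_\ell=\mu(m_0)$, which is positive since $\mu$ is
faithful. The events that such a word ends at $0$ are disjoint for different $\ell$, so
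$\sum_\ell p_\ell\le1$. As $p_\ell$ decreases, it follows that $\ell p_\ell\to0$.

(i) We construct $\Phi_\ell$. Let $Z\subset A$ be the abelian von Neumann algebra
generated by the $m_i$. Let $\Pi:\cB\to\cB$ be the product of the commuting conditional
expectations $x\mapsto m_ixm_i+(1-m_i)x(1-m_i)$. On a local element only those $i$ matter
for which $[i,i+\ell-1]$ meets its support. The map $\Pi$ is ucp and equivariant, and its
range commutes with $Z$.

Almost surely there are infinitely many markers in both directions. Between consecutive
markers $i<i'$, lay down those blocks $i+lN+[1,N]$, $l\ge0$, which fit into $[i+1,i']$.
For a finite interval $I$, let $\cG$ run over the finitely many possible collections of
blocks meeting $I$, and let $e_\cG\in Z$ be the event that $\cG$ occurs. Let
$\Gamma_\cG:\cS_I\to\cB$ act as the appropriate translate of $\Gamma$ on each block of
$\cG$, and as the trace on the remaining sites. The formulas
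\begin{equation*}
\Phi_\ell(a)=\sum_\cG e_\cG\,\Pi(\Gamma_\cG(a))\qquad(a\in\cS_I)
\end{equation*}
define ucp maps which are compatible for different $I$. They determine an element
$\Phi_\ell$ of $\cJ$.

(ii) Let $e_j\in Z$ be the event that the last marker at or before $0$ is congruent to
$-j$ modulo $N$. As $\ell\to\infty$ we have $\alpha(e_j)-e_{j-1}\to0$ strongly. Any weak
limit point of $(e_j)_j$ thus consists of elements fixed by $\alpha^N$, hence of scalars.
These are equal to one another and sum to $1$. So $e_j\to N^{-1}1$ weakly.

Let $a\in\cS_I$, and let $I^+$ be a finite interval containing $0$ and all points within
distance $N$ of $I$. Let $g\in Z$ be the event that no marker word meets $I^+$. Then
$\mu(1-g)\le(\ell+|I^+|)p_\ell\to0$, so $g\to1$ strongly. For $x\in\cB_{I^+}$ the element
$gxg$ commutes with all the $m_i$, whence $\Pi(x)g=gxg$. In particular $\Pi(x)\to x$
strongly. On the event $ge_j$ the blocks meeting $I$ are those used by $\Gamma_j$, and so
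$\Phi_\ell(a)g=\sum_je_j\,g\Gamma_j(a)g$. Consequently
\begin{equation*}
\Phi_\ell(a)-\sum_{j=1}^Ne_j\Gamma_j(a)\to0
\end{equation*}
strongly. It follows that $\Phi_\ell\to\bar\Gamma$. As the $e_j$ are mutually orthogonal,
it also follows that
$\|\Phi_\ell(a)\|_\mu^2\to\frac1N\sum_j\|\Gamma_j(a)\|_\mu^2$. This proves \eqref{defect}.

(iii) The state $\mu\circ\bar\Gamma$ is a mixture of $N$ periodic states, each with
entropy $S(\mu\circ\Gamma)$ on every one of its blocks. Hence
$s(\mu\circ\bar\Gamma)\le S(\mu\circ\Gamma)/N$, and the upper bound follows from upper
semicontinuity.

For the lower bound, let $\rho$ and $\sigma$ be the densities of $\mu$ on $\cB_{[1,N]}$ and
of $\mu\circ\Gamma$. Put $y=\log\rho-\Gamma(\log\sigma)$, where $\log\sigma$ is taken to be
zero on the kernel of $\sigma$. Then $\mu(y)=S(\mu\circ\Gamma)-S_N(B)$.

Fix $\ell$ and take $I=[1,n]$. In this paragraph and the next, $O(1)$ means bounded as
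$n\to\infty$. Write $\pi_\cG=\mu(e_\cG)$, and when this is non-zero define a state on $\cB$ by
$\omega_\cG=\pi_\cG^{-1}\mu(e_\cG\Pi(\cdot))$. Thus
\begin{equation*}
\mu\circ\Phi_\ell|_{\cS_I}=\sum_\cG\pi_\cG\,\omega_\cG\circ\Gamma_\cG,\qquad
\mu\circ\Pi=\sum_\cG\pi_\cG\,\omega_\cG.
\end{equation*}
Let $v_\cG$ be the number of sites of $I$ not covered by the blocks of $\cG$ contained in
$I$. On the union of those blocks, apply monotonicity of relative entropy to $\omega_\cG$
and the tensor product of copies of the invertible density $\rho$. Allowing for the
uncovered sites, we obtain
\begin{equation*}
S(\omega_\cG\circ\Gamma_\cG)\ge S(\omega_\cG|_{\cB_I})
+\sum_i\omega_\cG(\alpha^i(y))-v_\cG\log(dk),
\end{equation*}
the sum being over the blocks $i+[1,N]$ of $\cG$ contained in $I$.

We average this inequality with the weights $\pi_\cG$. Each marker leaves fewer than $N$
sites uncovered, so the mean of $v_\cG$ is at most $nNp_\ell+O(1)$. The sum over $i$ has mean
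$(n-N+1)\mu(f\Pi(y))$, where $f\in Z$ is the event that $[1,N]$ is a block. The collection
$\cG$ is determined by the markers in $[1-N,n+N]$ and one residue modulo $N$. Hence
$H(\pi)\le nH_2(p_\ell)+O(1)$, with $H_2$ the binary entropy. On $\cB_I$ the map $\Pi$ agrees
with a trace preserving conditional expectation on $\cB_{[1-\ell,n+\ell]}$, which cannot
decrease entropy. Therefore
\begin{equation*}
\sum_\cG\pi_\cG S(\omega_\cG|_{\cB_I})\ge S(\mu\circ\Pi|_{\cB_I})-H(\pi)
\ge ns(B)-nH_2(p_\ell)-O(1).
\end{equation*}
Using concavity, dividing by $n$ and letting $n\to\infty$, we conclude that
\begin{equation*}
s(\mu\circ\Phi_\ell)\ge s(B)+\mu(f\Pi(y))-H_2(p_\ell)-Np_\ell\log(dk).
\end{equation*}
As $\ell\to\infty$ we have $f-e_N\to0$ and $\Pi(y)\to y$ strongly, so
$\mu(f\Pi(y))\to\mu(y)/N$. This is the required bound.
\end{proof}

We can now show that a generic joining of sufficient entropy is an isomorphism.

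\begin{theorem}
Let $\bA$ be local and totally ergodic, with $\mu$ not a trace, and let
$\hcpa(\bA)<c<\log d$. In the non-empty compact set
\begin{equation*}
\cJ_c=\{\Phi\in\cJ:s(\mu\circ\Phi)\ge c\},
\end{equation*}
the $*$-homomorphisms $\Phi$ with $\Phi(\cS)''=A$ and $s(\mu\circ\Phi)=c$ form a residual
subset.
\end{theorem}

\begin{proof}
The set $\cJ_c$ is closed by upper semicontinuity, and contains $\Phi_{\tr}=\tr(\cdot)1$. For a
finite set $F$ of local contractions, a unitary $u\in A$ and $\varepsilon>0$, let
$O(F,u,\varepsilon)$ be the set of $\Phi\in\cJ$ such that
\begin{align*}
&D(\Phi,a)<\varepsilon\quad\text{for all }a\in F,\\
&\re\mu(u^*\Phi(b))>1-\varepsilon\quad\text{for some contraction }b\in\cS,\\
&s(\mu\circ\Phi)<c+\varepsilon.
\end{align*}
This set is open, since $D(\cdot,a)$ and the mean entropy are upper semicontinuous.

We claim that its intersection with $\cJ_c$ is dense in $\cJ_c$. Let $\Phi\in\cJ_c$. After mixing
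it with a small multiple of $\Phi_{\tr}$, we may assume $s(\mu\circ\Phi)>c$. Fix a neighbourhood
of $\Phi$ and a small $\delta>0$. Apply Proposition 5.4, with a sufficiently large finite set
containing $F$ and a sufficiently small error, and then Proposition 6.1. In view of Lemma
2.4(c), we obtain $\Phi'\in O(F,u,\delta)$ in the given neighbourhood, with
$s(\mu\circ\Phi')>c-\delta$. Put
\begin{equation*}
\Phi''=(1-t)\Phi'+t\Phi_{\tr},\qquad t=\frac{\delta}{\log d-c+\delta}.
\end{equation*}
Since mean entropy is affine, $\Phi''\in\cJ_c$ and $s(\mu\circ\Phi'')<c+\delta+t\log d$. Also
$\|\Phi''-\Phi'\|\le2t$. For small $\delta$ it follows that $\Phi''\in O(F,u,\varepsilon)$, and
$\Phi''$ can be taken as close to $\Phi$ as we wish. This proves the claim.

Let $F$ run over bases of the algebras $\cS_{[-r,r]}$, let $u$ run over a countable
$\|\cdot\|_\mu$-dense set of unitaries, and let $\varepsilon$ run over the numbers $1/n$. The
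intersection of the corresponding open sets is residual in $\cJ_c$. Let $\Phi$ belong to it.
Then $s(\mu\circ\Phi)=c$. The positive semidefinite quadratic form $D(\Phi,\cdot)$ vanishes on
the chosen bases, and hence identically. As $\mu$ is faithful and
$\Phi(a^*a)\ge\Phi(a)^*\Phi(a)$, equality holds for all $a$. By polarization $\Phi$ is a
$*$-homomorphism. By \eqref{unitary}, every unitary of $A$ is a $\|\cdot\|_\mu$-limit of
contractions in $\Phi(\cS)$, and hence a strong limit of them. So $\Phi(\cS)''=A$.
\end{proof}

The lower bound on $c$ cannot be improved:

\begin{proposition}
If $B$ is a generator of an ergodic system $\bA$, then $\hcpa(\bA)\le s(B)$.
\end{proposition}

\begin{proof}
Since the unitaries span $A$, it suffices to consider a finite set $F$ of unitaries in the
definition of $\hcpa$. Let $\delta>0$ and take $r$ from Corollary 3.3. Let $I=[1-r,n+r]$, and let
$q\in\cB_I$ be the $\delta$-typical projection. Since $q$ commutes with the density of $\mu$, there
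is a $\mu$-preserving conditional expectation $E$ of $\cB_I$ onto $C=q\cB_Iq+\C(1-q)$. It satisfies
$qE(x)q=qxq$, so $|E(x)-x|_\mu\le4\mu(1-q)^{1/2}$ for contractions $x$.

Put $P=E\circ E_{\cB_I}$, and let $Q$ be the inclusion of $C$ in $A$. Then
$\mu\circ Q\circ P=\mu$, and for large $n$,
\begin{equation*}
|QP(\alpha^j(u))-\alpha^j(u)|_\mu<2\delta\qquad(u\in F,\ 1\le j\le n).
\end{equation*}
Apply Lemma 2.4(c) to the contractions $\alpha^{-j}(QP(\alpha^j(u)))$. It shows that the same
differences are as small as we wish in $\|\cdot\|_\mu$, uniformly in $j$ and $n$, when $\delta$ is
small. Since $\rank C\le e^{(n+2r)(s(B)+\delta)}+1$, the result follows.
\end{proof}

This brings us to the main result of the paper.

\begin{theorem}
Let $\bA$ be a totally ergodic system whose state is not a trace, and let $d\ge2$. Then $\bA$ has a
generator isomorphic to $M_d$ if and only if $\bA$ is local and $\hcpa(\bA)<\log d$. In that case,
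for every $c$ with $\hcpa(\bA)<c<\log d$, there is such a generator $B$ with $s(B)=c$.
\end{theorem}

\begin{proof}
A system with a generator $B\cong M_d$ is local. Since $\mu$ is not a trace we have $s(B)<\log d$, and
Proposition 6.3 applies. Conversely, take $\Phi$ from Theorem 6.2 and put $B=\Phi(\cS_{\{0\}})$.
\end{proof}

Traces have to be excluded. The shift on $\bigotimes_\Z M_2$ with its trace has entropy
$\log2<\log3$, but a generator $M_3$ would carry the trace and force the entropy to be $\log3$.

The theorem identifies Voiculescu's entropy as a minimal mean entropy, and allows the dimension of a
spin chain to be reduced:

\begin{corollary}
Let $\bA$ be local and totally ergodic, with $\mu$ not a trace. Then $\bA$ has a generator if and only
if $\hcpa(\bA)<\infty$, and
\begin{equation*}
\hcpa(\bA)=\inf\{s(B):B\text{ is a generator of }\bA\}.
\end{equation*}
If $\bA$ has a generator of any dimension with mean entropy less than $\log d$, then it has a generator
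$M_d$.
\end{corollary}

\begin{proof}
Combine Theorem 6.4 with Proposition 6.3.
\end{proof}

For example, every totally ergodic system coming from a spin chain with mean entropy less than
$\log2$ and non-trivial sites is a chain of qubits. In the opposite direction, the mean entropy can be
raised at will:

\begin{corollary}
Let $0<h<c<\log d$. There is an invariant factor state $\psi$ on $\cS$, whose GNS vector is separating,
such that
\begin{equation*}
h(\psi)=h,\qquad s(\psi)=c,\qquad e(\psi)=c-h.
\end{equation*}
Its system is isomorphic to that of a product state.
\end{corollary}

\begin{proof}
Choose a faithful state on $M_d$ with entropy $h$, and let $\psi_0$ be the corresponding product state
on $\cS$. It defines a mixing system $\bA$ on a factor, with a faithful non-tracial state. Since
$\psi_0$ is a mixture of states which are pure on $\cS_{[1,n]}$, we have $F_n(\psi_0)=0$. So
$h(\psi_0)=s(\psi_0)=h$ by Theorem 4.3, and $\hcpa(\bA)\le h$ by Proposition 6.3. Take $\Phi$ from
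Theorem 6.2 and put $\psi=\mu\circ\Phi$. Its system is isomorphic to $\bA$, so $h(\psi)=h$, while
$s(\psi)=c$. Theorem 4.3 gives the value of $e(\psi)$.
\end{proof}

We end with a question which our methods leave open. The dynamical entropy is at most $\hcpa$
\cite[Section 3]{V}. For a system as in Corollary 6.5 with finite $\hcpa$, Theorem 4.3 shows that the
difference between the two is the infimum of $e(\mu|_{\cB})$ over all generators $B$. So they agree
whenever one generator has $e=0$, and then the threshold in Theorem 6.4 is the dynamical entropy itself.
We do not know whether this infimum always vanishes.

\begin{thebibliography}{99}

\bibitem{AC} L. Accardi and C. Cecchini, Conditional expectations in von Neumann algebras and a theorem
of Takesaki, J. Funct. Anal. 45 (1982), 245--273.

\bibitem{BNU} F. Benatti, H. Narnhofer and A. Uhlmann, Decompositions of quantum states with respect to
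entropy, Rep. Math. Phys. 38 (1996), 123--141.

\bibitem{BDSW} C. H. Bennett, D. P. DiVincenzo, J. A. Smolin and W. K. Wootters, Mixed-state
entanglement and quantum error correction, Phys. Rev. A 54 (1996), 3824--3851.

\bibitem{BKSS} I. Bjelakovi\'c, T. Kr\"uger, R. Siegmund-Schultze and A. Szko{\l}a, The Shannon-McMillan
theorem for ergodic quantum lattice systems, Invent. Math. 155 (2004), 203--222.

\bibitem{BR} O. Bratteli and D. W. Robinson, Operator algebras and quantum statistical mechanics 2,
second edition, Springer, 1997.

\bibitem{BKS} R. Burton, M. Keane and J. Serafin, Residuality of dynamical morphisms, Colloq. Math.
84/85 (2000), 307--317.

\bibitem{BuR} R. Burton and A. Rothstein, Isomorphism theorems in ergodic theory, technical report,
Oregon State University, 1977.

\bibitem{CNT} A. Connes, H. Narnhofer and W. Thirring, Dynamical entropy of C*-algebras and von Neumann
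algebras, Comm. Math. Phys. 112 (1987), 691--719.

\bibitem{D} R. Duvenhage, Relatively independent joinings and subsystems of W*-dynamical systems,
Studia Math. 209 (2012), 21--41.

\bibitem{HW} P. Hausladen and W. K. Wootters, A `pretty good' measurement for distinguishing quantum
states, J. Modern Opt. 41 (1994), 2385--2390.

\bibitem{HHWY} P. Hayden, M. Horodecki, A. Winter and J. Yard, A decoupling approach to the quantum
capacity, Open Syst. Inf. Dyn. 15 (2008), 7--19.

\bibitem{HSW} P. Hayden, P. W. Shor and A. Winter, Random quantum codes from Gaussian ensembles and an
uncertainty relation, Open Syst. Inf. Dyn. 15 (2008), 71--89.

\bibitem{HT} F. Hiai and M. Tsukada, Strong martingale convergence of generalized conditional
expectations on von Neumann algebras, Trans. Amer. Math. Soc. 282 (1984), 791--798.

\bibitem{K} W. Krieger, On entropy and generators of measure-preserving transformations, Trans. Amer.
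Math. Soc. 149 (1970), 453--464.

\bibitem{LL} R. Liu and L. van Luijk, An entropic characterization of Haag duality, arXiv:2609.13550.

\bibitem{Moh} A. Mohari, Translation invariant state and its mean entropy-I, arXiv:1705.11038.

\bibitem{Mor} H. Moriya, Variational principle and the dynamical entropy of space translation, Rev.
Math. Phys. 11 (1999), 1315--1328.

\bibitem{NS} S. Neshveyev and E. St{\o}rmer, Dynamical entropy in operator algebras, Springer, 2006.

\bibitem{OP} M. Ohya and D. Petz, Quantum entropy and its use, Springer, 1993.

\bibitem{PS} Y. M. Park and H. H. Shin, Dynamical entropy of space translations of CAR and CCR algebras
with respect to quasi-free states, Comm. Math. Phys. 152 (1993), 497--537.

\bibitem{PW} W. Pusz and S. L. Woronowicz, Functional calculus for sesquilinear forms and the
purification map, Rep. Math. Phys. 8 (1975), 159--170.

\bibitem{ST} J.-L. Sauvageot and J.-P. Thouvenot, Une nouvelle d\'efinition de l'entropie dynamique des
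syst\`emes non commutatifs, Comm. Math. Phys. 145 (1992), 411--423.

\bibitem{V} D. Voiculescu, Dynamical approximation entropies and topological entropy in operator
algebras, Comm. Math. Phys. 170 (1995), 249--281.

\end{thebibliography}

\end{document}
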